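\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\vs}{\varsigma}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Special Lagrangian cones of every genus]{Special Lagrangian cones with embedded links of every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which surfaces are links of special Lagrangian cones in $\C^3$ with an isolated singularity. For every $g\ge2$ we construct infinitely many non-isometric cones whose link is an embedded surface of genus $g$. The links are obtained by attaching $g-1$ totally geodesic spheres to a long $S^1$-invariant torus, using two Lagrangian catenoids for each sphere.
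\end{abstract}

\maketitle

\section{Introduction}

A submanifold of a Calabi--Yau manifold is special Lagrangian if it is calibrated by the real part of the holomorphic volume form \cite{HL}. The singularities of such submanifolds govern the compactness of their moduli spaces, and hence enter the Strominger--Yau--Zaslow picture of mirror symmetry \cite{SYZ}. The basic local models are the regular special Lagrangian cones in $\C^n$, those whose link in $S^{2n-1}$ is compact, connected and embedded \cite{Jsurvey}. The links are called special Legendrian. In $\C^3$ the link is a closed orientable surface, and one would like to know which genera occur.

A link of genus zero is totally geodesic \cite{Yau,Has}. Haskins \cite{Has} constructed infinitely many non-isometric cones whose links are embedded $S^1$-invariant tori. Further immersed tori were found by Joyce \cite{Jsym}, and by Carberry and McIntosh \cite{CM}, whose examples come in families of arbitrarily large dimension. In higher genus there are two constructions. Haskins and Kapouleas \cite{HK} obtained infinitely many immersed links of each odd genus, and also treated genus four; embeddedness was not established. Recently Heller, Ouyang and Pedit \cite{HOP} found the first embedded links of genus greater than one, a surface of genus $\frac12(d-1)(d-2)$ for each sufficiently large $d$. To our knowledge no link of genus two was known, even an immersed one, and infinitely many embedded links were not known in any genus $g\geq 2$.

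Our main result extends the theorem of Haskins to every genus.

\begin{mtheorem}\label{main}
For every $g\ge1$ there are infinitely many pairwise non-isometric special Lagrangian cones in $\C^3$ whose link is an embedded closed surface of genus $g$.
\end{mtheorem}

The range of $g$ is sharp, since genus zero gives only planes. The Hopf projections of the links are minimal Lagrangian immersions in $\C P^2$, which therefore exist in every genus. The case $g=1$ of Theorem \ref{main} is due to Haskins. The other cases follow from a more precise statement.

\begin{mtheorem}\label{precise}
Let $g\ge2$. For infinitely many positive integers $q$ there is an embedded special Legendrian surface $\Sigma_q\subset S^5$ of genus $g$ with the following properties.

\noindent (i) $\Sigma_q$ is invariant under a group of $4(g-1)$ isometries of $S^5$.

\noindent (ii) $\Sigma_q$ is a perturbation of the surface formed from an $S^1$-invariant torus and $g-1$ totally geodesic spheres by joining each sphere to the torus with two Lagrangian catenoids. Their waist radius is comparable to $(q\log q)^{-1/2}$.

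\noindent (iii) The area of $\Sigma_q$ is comparable to $q$.
\end{mtheorem}

The strategy is as follows. We start with one of the tori $u_{\alpha,0}$ of \cite{Has}, whose $S^1$-orbits have length of order $q$. We choose it to miss the real sphere $S^5\cap\R^3$, but to be joined to it at two antipodal points by Reeb chords of length $\ell\sim1/q$. A catenoid of waist radius about $\sqrt\tau$ spans such a chord when $\ell=2\tau\log(1/\tau)$. Inserting the two catenoids adds one handle, and a cyclic symmetry repeats this $g-1$ times along the torus. The resulting surface fails to be special by an error of order $\tau$. Because of the logarithm, $\tau$ is much smaller than $1/q$, and we use this twice. First, a conservation law shows that the length of the torus costs only one factor of $q$ in the nonlinear estimates. Second, the sheets of the torus are about $1/q$ apart, so a correction of order $\tau$ cannot make them meet.

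The general scheme follows Haskins and Kapouleas \cite{HK}: one builds a symmetric Legendrian surface, inverts $\Delta+6$ modulo a substitute kernel, and uses balancing formulae. Their tori are necklaces of many spheres and small necks. Ours do not degenerate locally, and the number of necks is independent of $q$. Legendrian lifts of Lawlor necks \cite{Law} were used in gluing by Butscher \cite{But}. The relation between the chord length and $\tau\log\tau$ also underlies the gluing obstruction of Li \cite{Li}, which concerns surfaces near a fixed immersed link. Our surfaces have unbounded area, so it does not apply to them.

The paper is organized as follows. Section 2 contains the conservation law and a formula for Legendrian graphs. Section 3 describes the tori, and Section 4 the initial surfaces. We solve the linearized equation in Section 5 and the nonlinear equation in Section 6. In Section 7 we prove embeddedness and deduce the main results.

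Throughout, $g\geq 2$ is fixed and $k=g-1$. We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of $q$, and $a\asymp b$ if $a\lesssim b\lesssim a$. We always take $q$ large.

\section{Special Lagrangian cones in $\C^3$}

\subsection{The Lagrangian angle}
Let $\langle\,,\rangle$ be the Euclidean inner product on $\C^3$, let $\Omega=dz_1\wedge dz_2\wedge dz_3$, and let $\gamma=\langle iz,dz\rangle$ be the contact form of $S^5$. An immersion $X:\Sigma\to S^5$ of a surface is \emph{Legendrian} if $X^*\gamma=0$. If $e_1,e_2$ is an orthonormal tangent frame, then $(X,e_1,e_2)$ is a unitary frame of $\C^3$. The \emph{Lagrangian angle} $\vt\in\R/\pi\Z$ is defined by $\det(X,e_1,e_2)=\pm e^{i\vt}$. When $\vt$ is everywhere close to $0$ we regard it as a small real number, and orient $\Sigma$ so that the sign is $+$. The immersion is \emph{special Legendrian} if $\vt\equiv0$. This holds exactly when the cone on $X$ is special Lagrangian, and then $X$ is minimal \cite{HL,Has}.

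We need the following form of the balancing formula.

\begin{lemma}\label{flux}
For each trace-free Hermitian form $H(z)=\langle Hz,z\rangle$ there is a smooth $1$-form $\beta_H$ on $\C^3$ such that
$$X^*d\beta_H=H(X)\sin\vt\,dA$$
for every Legendrian immersion $X$ with small Lagrangian angle.
\end{lemma}

\begin{proof}
The flow of $V(z)=iHz$ preserves $\Omega$. Hence $\iota_V\Omega$ is closed, and we can choose $\beta_H$ with $d\beta_H=-\Re\iota_V\Omega$. Expanding $V$ in the frame $(X,e_1,e_2)$ gives $\Omega(V,e_1,e_2)=iH(X)e^{i\vt}$.
\end{proof}

\subsection{Legendrian graphs}
Let $X$ be a smooth Legendrian immersion with induced metric $g_\Sigma$ and cubic form $C(a,b,c)=\langle \mathrm{II}(a,b),i\,dX(c)\rangle$. Suppose that $r:\Sigma\to(0,1]$ is a function such that
\begin{equation}\label{bdd}
r^{-2}g_\Sigma\text{ has bounded geometry},\quad |\nabla^jr|\lesssim r^{1-j},\quad |\nabla^jC|\lesssim r^{-1-j}.
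\end{equation}
Fix $\alpha\in(0,1)$. For $w\in\Sigma$, let $\|\cdot\|_{j,w}$ be the $C^{j,\alpha}$ norm, in the metric $r^{-2}g_\Sigma$, on a ball of fixed small radius about $w$.

Let $f\in C^{2,\alpha}(\Sigma)$, and assume that $r^{-2}\|df\|_{1,w}$ is sufficiently small for all $w$. By the implicit function theorem, applied pointwise, there is a unique vector field $v$ with $|v|/r$ small and
\begin{equation}\label{v}
2c_v\langle v,\cdot\rangle-C(v,v,\cdot)=df,\qquad c_v=\sqrt{1-|v|^2}.
\end{equation}
Define
$$X_f=e^{if}\big(c_vX+i\,dX(v)\big),\qquad \cL=\Delta+6 .$$

\begin{lemma}\label{graph}
$X_f$ is a Legendrian immersion, and
$$\|X_f-X\|_{1,w}\lesssim|f(w)|+r^{-1}\|df\|_{1,w}.$$
Its Lagrangian angle is $\vt_f=\vt+\frac12\cL f+Q(f)$, where $Q(0)=0$ and
$$\|r^2(Q(f)-Q(\tilde f))\|_{0,w}\lesssim r^{-2}\big(\|df\|_{1,w}+\|d\tilde f\|_{1,w}\big)\|df-d\tilde f\|_{1,w}.$$
\end{lemma}

\begin{proof}
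Put $\hat X=e^{-if}X_f=c_vX+i\sum v_be_b$. Then
$$\partial_a\hat X=(\partial_ac_v-iv_a)X+\sum_b\big(c_v\delta_{ab}-C(e_a,v,e_b)+i\nabla_av_b\big)e_b .$$
It follows that $X_f^*\gamma=df-2c_v\langle v,\cdot\rangle+C(v,v,\cdot)=0$. It also follows that
$$\det(X_f,\partial_1X_f,\partial_2X_f)=e^{i(\vt+3f)}\Big(1-\sum_aC(e_a,v,e_a)+i\operatorname{div}v+\cdots\Big),$$
where the omitted terms are smooth in $(v,C(\cdot,v,\cdot),\nabla v)$ and vanish to second order. By \eqref{bdd} and \eqref{v}, the pair $(v/r,\nabla v)$ is a uniformly smooth function of $(\nabla f/r,\nabla^2f)$, with linear part $\frac12(\nabla f/r,\nabla^2f)$. Taking the argument of the determinant gives the formula for $\vt_f$, and the estimates follow.
\end{proof}

The construction is natural. If a unitary or antiunitary map preserves $X$, then it preserves $X_f$ provided that $f$ is invariant, respectively changes sign, under it.

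\section{$S^1$-invariant special Legendrian tori}

\subsection{The immersions}
We recall the immersions $u_{\alpha,0}$ of \cite{Has} in a convenient normalization. Let $\lambda=\diag(\lambda_1,\lambda_2,\lambda_3)$ be trace-free, with $\lambda_1>\lambda_2>0>\lambda_3$. Let $x(t)\in\R^3$ solve
$$x'=\lambda x\times x,\qquad x(0)=(0,a_2,a_3),$$
where $a_2,a_3>0$, $a_2^2=-\lambda_3/(\lambda_2-\lambda_3)$ and $a_3^2=\lambda_2/(\lambda_2-\lambda_3)$. Then $x$ runs around the curve $\{|x|=1,\ \langle\lambda x,x\rangle=0,\ x_3>0\}$, whose projection to the $(x_1,x_2)$-plane is an ellipse. Let $2P$ be its period. By the symmetries of the equation,
\begin{equation}\label{xsym}
x(-t)=(-x_1,x_2,x_3)(t),\qquad x(t+P)=(-x_1,-x_2,x_3)(t).
\end{equation}
Put $y=|\lambda x|^2=|x'|^2>0$ and
$$u(s,t)=e^{is\lambda}\big(x_1(t),x_2(t),ix_3(t)\big).$$
The vectors $x,\lambda x/\sqrt y,x'/\sqrt y$ are orthonormal. Hence $u$ is Legendrian, with metric $y(ds^2+dt^2)$ and $\det(u,u_s,u_t)=y$. So $u$ is special Legendrian, and
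$$y\cL=\partial_s^2+\mathcal A,\qquad \mathcal A=\partial_t^2+6y .$$
We write $\oint$ for the integral over $t\in\R/2P\Z$.

\begin{lemma}\label{lame}
On even $2P$-periodic functions, $\mathcal A$ has exactly three nonnegative eigenvalues $m_1^2,m_2^2,m_3^2$. The eigenfunctions and frequencies are
$$h_1=y,\quad h_2=x_2x_3,\quad h_3=x_1^2-x_2^2,$$
$$m_1=\Big(2\sum\lambda_j^2\Big)^{1/2},\quad m_2=\lambda_2-\lambda_3,\quad m_3=0 .$$
Under $t\mapsto P-t$, the functions $h_1,h_3$ are invariant and $h_2$ changes sign.
\end{lemma}

\begin{proof}
Minimality gives $\Delta u=-2u$, that is, $x_a''=(\lambda_a^2-2y)x_a$. Orthonormality of the frame gives $x_a'x_b'=y\delta_{ab}-(y+\lambda_a\lambda_b)x_ax_b$. Therefore
$$\mathcal A(x_ax_b)=(\lambda_a-\lambda_b)^2x_ax_b+2y\delta_{ab},$$
and so $\mathcal Ah_j=m_j^2h_j$. On $(0,P)$ the point $(x_1,x_2)$ covers half of the ellipse, so $h_j$ has exactly $j-1$ zeros there. By Sturm's theorem these are the first three Neumann eigenfunctions on $[0,P]$. The last assertion follows from \eqref{xsym}.
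\end{proof}

\subsection{The choice of parameters}
Let $S=S^5\cap\R^3$ and $D=\diag(-1,-1,1)$. The Legendre function
$$\mathsf Q(c)=\tfrac14(3c^2-1)\log\frac{1+c}{1-c}-\tfrac32c$$
is odd. For $p\in S$, the function $\mathsf Q(\langle\,\cdot\,,p\rangle)$ is annihilated by $\cL$ on $S\setminus\{\pm p\}$ and has logarithmic poles at $\pm p$. The next lemma will be used only in Section 7.

\begin{lemma}\label{leg}
Let $p=-(0,a_2,a_3)\in S$ with $a_2,a_3>0$, and let $U=\mathsf Q(\langle\,\cdot\,,p\rangle)$. If $a_3$ is sufficiently small, then $U(0,0,1)\ne0$, and the function $U-U\circ D$ on $S\setminus\{\pm p,\pm Dp\}$ has no zero which is a critical point.
\end{lemma}

\begin{proof}
The first claim holds because $\mathsf Q(0)=0$ and $\mathsf Q'(0)=-2$. For the second, write
$$U-U\circ D=-\mathsf Q(a_2x_2+a_3x_3)-\mathsf Q(a_2x_2-a_3x_3).$$
Since $\mathsf Q(c)\to\pm\infty$ as $c\to\pm1$, the two terms have the same sign on fixed small neighbourhoods of $\pm(0,1,0)$ once $a_3$ is small. Outside these neighbourhoods the function tends to $-2\mathsf Q(x_2)$ in $C^1$ as $a_3\to0$. The limit has no critical zero there, because $\mathsf Q$ is a nonzero solution of a regular linear second order equation on $(-1,1)$.
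\end{proof}

Fix $n\ge5$ with $n\equiv1\pmod4$, so large that Lemma \ref{leg} holds for $a_3^2=2/(n+4)$. For $q$ a positive multiple of $4k(n-2)$, put
$$(l_1,l_2,l_3)=\big(nq+1,\ 2q+1,\ -(n+2)q-2\big),\qquad\lambda_j=l_j/q,\qquad\Lambda=\pi q/k .$$
The integers $l_1,l_2$ are odd. They are coprime, since $nl_2-2l_1=n-2$ and $l_2\equiv1\pmod{n-2}$.

As $q\to\infty$ we have $\lambda\to\diag(n,2,-n-2)$. So $x$, $P$, $h_j$ and $m_j$ converge, $a_3^2\to2/(n+4)$, and the negative eigenvalues of $\mathcal A$ stay bounded away from zero. We use the same letters for the limits, and when taking limits we rescale $t$ so that the periods agree. We have
$$m_1\Lambda=\frac{2\pi q}{k}\sqrt{(n+1)^2+3}+\mathrm{const}+o(1),\qquad m_2\Lambda\equiv\frac{3\pi}k\pmod{2\pi}.$$
The square root is irrational. By equidistribution, infinitely many of our $q$ satisfy
\begin{equation}\label{nonres}
|\sin m_1\Lambda|\ge\tfrac12 .
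\end{equation}
From now on we consider only these $q$. We call the cases $k=1,3$ \emph{resonant}; in these $\sin m_2\Lambda=0$. In all other cases $\sin m_2\Lambda$ is a nonzero constant.

\subsection{The position of the torus}
Let $T=u(\R^2)$. It lies in
$$M=\Big\{z\in S^5:\sum\lambda_j|z_j|^2=0,\ \Re(z_1z_2z_3)=0\Big\}.$$

\begin{lemma}\label{pos}
(i) $M$ is a compact embedded $3$-manifold depending smoothly on $\lambda$. It meets $S$ in finitely many points, and its tangent space at each of them is $i\R^3$.

\noindent(ii) $T$ is an embedded torus, with period lattice generated by $(\pi q,P)$ and $(0,2P)$. If $z,z'\in T$ and $|z-z'|=o(1/q)$, then their distance in $T$ tends to zero.

\noindent(iii) $\dist(T,S)\gtrsim1/q$.
\end{lemma}

\begin{proof}
Let $\mathbb T\subset \mathrm{SU}(3)$ be the diagonal torus, and consider the map
$$\mathbb T\times\R/2P\Z\to M,\qquad(\mu,t)\mapsto\mu\,u(0,t).$$
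A point of $M$ has at most one zero coordinate, so $\mathbb T$ acts freely on $M$. Moreover $u_t$ is orthogonal to the orbits, so the map is an immersion. Comparing the moduli of the coordinates and the sign of $\Im(z_1z_2z_3)$ shows that it is onto, and that its fibres are the orbits of the free involution $(\mu,t)\mapsto(\mu D,t+P)$. Thus $M$ is embedded.

A point of $S\cap M$ has $z_1=0$ or $z_2=0$, and there are eight such points. If $z_1=0$ then $\mu_2=\pm1$ and $\mu_1=\pm i$. If $z_2=0$ then $\mu_1=\pm1$ and $\mu_2=\pm i$. In both cases $\mu u_t$ and the orbit directions are imaginary. This proves (i).

The character $\Xi(\mu)=\mu_1^{l_2}\mu_2^{-l_1}$ has kernel $\{e^{is\lambda}\}$, because $l_1,l_2$ are coprime. This circle has period $2\pi q$ and contains $D=e^{i\pi q\lambda}$. Its strands in $\mathbb T$ are a distance $\asymp1/q$ apart, which proves (ii).

Finally, $\Xi$ descends to a function on $M$ with Lipschitz constant $O(q)$. It equals $1$ on $T$, and it equals $\pm i$ on $S\cap M$ because $l_1,l_2$ are odd. Hence $\dist(T,S\cap M)\gtrsim1/q$. By the transversality in (i), $\dist(z,S)\gtrsim\dist(z,S\cap M)$ for $z\in M$. This proves (iii).
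\end{proof}

\section{The initial surfaces}

\subsection{Symmetries and Reeb chords}
Define
$$\rho(z)=(-z_1,z_2,z_3),\qquad\sigma(z)=(\bar z_1,-\bar z_2,-\bar z_3),$$
$$\nu=e^{2i\Lambda\lambda}=\diag(e^{2\pi i/k},e^{2\pi i/k},e^{-4\pi i/k}).$$
These generate a group $G$ of order $4k$, in which $\rho$ is central and $\sigma\nu\sigma=\nu^{-1}$. By \eqref{xsym},
$$\rho u(s,t)=u(s,-t),\quad\sigma u(s,t)=u(-s,P-t),\quad\nu u(s,t)=u(s+2\Lambda,t).$$
The maps $\rho$ and $\sigma$ preserve $S$, and $\rho\sigma=-1$ on $S$. We call a function \emph{equivariant} if it is invariant under $\rho$ and $\nu$ and changes sign under $\sigma$. The Lagrangian angle of a $G$-invariant Legendrian surface is equivariant.

Put
$$p=-(0,a_2,a_3),\qquad s_*=\frac{(n+4)\pi}{2m_2}<\frac\pi2,\qquad\ell=\frac{\pi(n-2)}{2((n+4)q+3)} .$$
Modulo $2\pi$ we have $\lambda_2s_*=\pi+\ell$, $\lambda_3s_*=\frac\pi2+\ell$ and $\lambda_1s_*=\frac\pi2-2\ell$. Hence at $(s_*,0)$,
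\begin{equation}\label{chord}
u=e^{i\ell}p,\qquad u_s=ie^{i\ell}\lambda p,\qquad u_t\in ie^{-2i\ell}\,\R\,(1,0,0).
\end{equation}
So a Reeb chord of length $\ell$ joins $p\in S$ to $T$. Its image under $\sigma$ joins $-p$ to $T$. Define the small numbers $\tau$ and $\eps$ by
$$\ell=2\tau\log(1/\tau),\qquad\eps=1/\log(1/\tau).$$
Then
\begin{equation}\label{scales}
\tau\asymp\frac1{q\log q},\qquad\Lambda\tau\asymp\eps,\qquad\ell=o(\sqrt\tau).
\end{equation}

\subsection{The necks}
Let $\xi,\eta\in p^\perp\subset\R^3$ and $\zeta=\xi+i\eta$. In the chart
$$(\xi,\eta,\psi)\mapsto e^{i\psi}\big(\sqrt{1-|\zeta|^2}\,p+\zeta\big)$$
we have $\gamma=d\psi+\xi\cdot d\eta-\eta\cdot d\xi$ and $S=\{\eta=0,\ \psi=0\}$. By \eqref{chord}, the sheet of $T$ through $e^{i\ell}p$ is given by
$$\xi=\nabla F_0(\eta),\qquad\psi-\xi\cdot\eta=\ell-2F_0(\eta).$$
Here $F_0$ is defined on a fixed disc and has uniformly bounded derivatives, with $F_0(0)=0$, $\nabla F_0(0)=0$ and $\nabla^2F_0(0)=O(\ell)$. Precompose the chart with the map
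$$(\xi,\eta,\psi)\mapsto\big(\xi+\nabla F_0(\eta),\ \eta,\ \psi+\eta\cdot\nabla F_0(\eta)-2F_0(\eta)\big).$$
This map preserves $\gamma$, commutes with $\rho$ and fixes $\{\eta=0\}$ pointwise. Its derivative along the $\psi$-axis is $I+O(\ell)$. We use the resulting coordinates from now on. In them, $S$ is still $\{\eta=0,\ \psi=0\}$, and the sheet of $T$ is $\{\xi=0,\ \psi=\ell\}$.

With $e(\phi)$ running over the unit circle of $p^\perp$, the Legendrian lift of the Lagrangian catenoid is
\begin{equation}\label{cat}
\xi=\sqrt\tau e^{\vs}e(\phi),\quad\eta=-\sqrt\tau e^{-\vs}e(\phi),\quad\psi=-2\tau\log|\xi|=\ell+2\tau\log|\eta| .
\end{equation}
Let $F=-\tau(\log|\cdot|+\frac12)$. The halves $\vs\ge0$ and $\vs\le0$ are the graphs
$$\{\eta=\nabla F(\xi),\ \psi+\xi\cdot\eta=2F(\xi)\},\qquad\{\xi=\nabla F(\eta),\ \psi-\xi\cdot\eta=\ell-2F(\eta)\}$$
over $|\xi|\ge\sqrt\tau$ and $|\eta|\ge\sqrt\tau$. Such graphs are Legendrian for any function $F$. Fix a small $r_0>0$, and multiply $F$ by a fixed radial cutoff function which is $1$ up to radius $2r_0$ and $0$ beyond radius $3r_0$. We obtain a $\rho$-invariant Legendrian annulus which agrees with $S$ at one end and with $T$ at the other.

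Now take $T$ and $k$ disjoint abstract spheres, the $j$th of which is mapped to $\nu^jS$. Join them by the $2k$ images of this annulus under $G$, removing the corresponding discs. The annuli lie near the points $\pm\nu^jp$, which are distinct and remain so in the limit. The result is a closed connected surface $\Sigma$ with an action of $G$, and a Legendrian immersion $X:\Sigma\to S^5$ which commutes with $G$. When $k$ is even, $\nu^{k/2}=D$ and the spheres $\nu^jS$ coincide in pairs. We return to this in Section 7.

Cutting along the waists $\vs=0$ divides $\Sigma$ into a \emph{torus part} and $k$ \emph{sphere parts}. The \emph{neck} $N$ is the region $|\vs|\le\vs_0$ of \eqref{cat}, where $\sqrt\tau e^{\vs_0}=r_0$. Thus $\vs_0\asymp1/\eps$. On $N$ put
$$r=|\zeta|=\sqrt{2\tau\cosh2\vs}.$$
Extend $r$ to a $G$-invariant function on $\Sigma$ which equals $1$ outside the annuli, and which outside the necks is comparable to $1$ with bounded derivatives.

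\begin{lemma}\label{init}
(i) Condition \eqref{bdd} holds uniformly in $q$. On $N$ we have $r^{-2}g_\Sigma=d\vs^2+d\phi^2+O(r)$, together with all derivatives in $(\vs,\phi)$.

\noindent(ii) The angle $\vt$ vanishes outside the annuli, and $\|\vt\|_{0,w}\lesssim\tau/r$.

\noindent(iii) $\Sigma$ is orientable and has genus $k+1=g$.
\end{lemma}

\begin{proof}
On the contact planes the round metric is $|d\zeta|^2$, up to a relative error $O(|\zeta|+\ell)$ which depends smoothly on $\zeta$. On the catenoid, $|d\zeta|^2=r^2(d\vs^2+d\phi^2)$, and all derivatives of $(\zeta,\psi)$ in $(\vs,\phi)$ are $O(r)$. Since $\ell\lesssim r$, this gives (i).

Consider the half $\vs\ge0$. The angle of the graph of a function $F$ is $\Theta(\xi,F,\nabla F,\nabla^2F)$, where $\Theta$ has uniformly bounded derivatives for bounded $\nabla^2F$. Since $S$ is special Legendrian, $\Theta(\xi,0,0,0)=0$. Also $\Theta(0,0,0,A)=\arg\det(I+iA)+O(\ell)$, together with its derivatives in $A$. Hence
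$$\Theta(\xi,F,\nabla F,A)=\arg\det(I+iA)+O\big(|F|+|\nabla F|+(|\xi|+\ell)|A|\big).$$
Where there is no cutoff, $A=\nabla^2F$ is trace-free, so the first term vanishes. The remainder is $O(\tau/r)$, and so are its derivatives in $(\vs,\phi)$. In the cutoff region all terms are $O(\tau)$. The other half is treated in the same way, using that $T$ is special Legendrian; modulo $\pi$, the leading term is then $-\arg\det(I+iA)$. This proves (ii).

Since $\vt$ is small, $\Sigma$ is orientable. Its Euler characteristic is $2k-2\cdot2k=-2k$.
\end{proof}

\section{The linearized equation}

\subsection{Norms}
Let $|s|_\Lambda=\dist(s,\Lambda\Z)$. This is a $G$-invariant function on $T$, and the annuli are attached within $\{|s|_\Lambda<2\}$. We call $\{|s|_\Lambda\ge3\}$ the \emph{long part} of $\Sigma$. There $X=u$ and $r=1$. An equivariant function on the long part is even in $t$, and is determined by its values for $s\in I=[3,\Lambda-3]$. For such a function $E$ put
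$$E_j(s)=\oint h_j\,y\,E\,dt .$$
Define a weight by
$$W=e^{-|s|_\Lambda}+\Lambda^{-1}\ \text{ on the long part},\qquad W=r^{1/2}+\eps\tau r^{-2}\ \text{ elsewhere}.$$
For equivariant $f\in C^{2,\alpha}(\Sigma)$ and $E\in C^{0,\alpha}(\Sigma)$, set
\begin{align*}
\|f\|_*&=\sup|f|+\sup_w\,(r^{1/2}+\eps)^{-1}\|df\|_{1,w},\\
\|E\|_{**}&=\sup_w\,W^{-1}\|r^2E\|_{0,w}+\inf\Big\{\int_I|\Pi|\,ds:\Pi'=E_3\Big\}.
\end{align*}
The last term is needed because $m_3=0$. Note that $\int_I|E_j|\,ds\lesssim\|E\|_{**}$.

\subsection{Estimates on the necks}

\begin{lemma}\label{neck}
Let $f$ be equivariant, with $\sup|f|\le1$ and $\|r^2\cL f\|_{0,w}\lesssim W$. Then $\|f\|_*\lesssim1$. If also $|r^2\cL f|\le bW$ on $N$, then for $2\sqrt\tau\le r_1\le r_0$,
$$\sup_{N\cap\{r\le r_1\}}|f|\le\sup_{N\cap\{r=r_1\}}|f|+C(r_1+b).$$
\end{lemma}

\begin{proof}
The Schauder estimates give $\|f\|_{2,w}\lesssim1$, which suffices where $r\asymp1$. On $N$, Lemma \ref{init}(i) then gives
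\begin{equation}\label{flat}
f_{\vs\vs}+f_{\phi\phi}=r^2\cL f+O(r)\quad\text{in }C^{0,\alpha}.
\end{equation}
The right side is $O(W)$. We have $W\lesssim r^{1/2}+\eps$, $r^{1/2}\asymp\cosh(\vs/2)/\cosh(\vs_0/2)$ and $\tau r^{-2}\asymp e^{-2|\vs|}$.

Let $\bar f(\vs)$ be the average of $f$ in $\phi$. Integrating \eqref{flat} gives $\bar f'(\vs)-\bar f'(0)=O(r^{1/2}+\eps)$. The averages of $\bar f'$ and of $r^{1/2}$ over $[-\vs_0,\vs_0]$ are $O(1/\vs_0)=O(\eps)$. Hence $\bar f'(0)=O(\eps)$ and $|\bar f'|\lesssim r^{1/2}+\eps$.

Let $\mathsf n(\vs)$ be the $L^2(d\phi)$ norm of $f-\bar f$. It is bounded, and $\mathsf n''\ge\mathsf n-C(r^{1/2}+\eps)$ wherever $\mathsf n>0$. Comparison with a multiple of $\cosh(\vs/2)/\cosh(\vs_0/2)+\eps$ gives $\mathsf n\lesssim r^{1/2}+\eps$. Interior estimates for \eqref{flat}, applied to $f-\bar f(\vs(w))$, now give $\|df\|_{1,w}\lesssim r^{1/2}+\eps$.

For the last claim write $N\cap\{r\le r_1\}=\{|\vs|\le\vs_1\}$. Use as a barrier in \eqref{flat} the function of $\vs$ which vanishes at $\pm\vs_1$ and has second derivative $-C(r+bW)$. It is at most
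$$C\int_{-\vs_1}^{\vs_1}(\vs_1-|\vs|)(r+bW)\,d\vs\lesssim r_1+b\,r_1^{1/2}+b\,\eps\vs_0\lesssim r_1+b .\qedhere$$
\end{proof}

\subsection{Uniform invertibility}
Let $H_2(z)=\Im(z_3\bar z_2)$, so that $H_2\circ u=\cos(m_2s)h_2$. In the resonant cases $H_2$ is equivariant. In these cases put
$$\kappa=\chi_1(|s|_\Lambda)\,H_2\circ u,$$
where $\chi_1\ge0$ is a fixed nonzero smooth function supported in $(3,4)$. Otherwise put $\kappa=0$. In all cases $\|\kappa\|_{**}\lesssim1$.

\begin{prop}\label{linear}
For every equivariant $E\in C^{0,\alpha}(\Sigma)$ there are an equivariant $f\in C^{2,\alpha}(\Sigma)$ and $c\in\R$, depending linearly on $E$, such that
$$\cL f=E+c\kappa,\qquad\|f\|_*+|c|\lesssim\|E\|_{**}.$$
\end{prop}

\begin{proof}
We require $\int f\kappa\,dA=0$, and $c=0$ if $\kappa=0$. The problem is then Fredholm of index zero, so it is enough to prove the estimate. By Lemma \ref{neck} it is enough to bound $\sup|f|+|c|$. If no such bound holds, there are solutions along a sequence $q\to\infty$ with
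$$\sup|f|+|c|=1,\qquad\|E\|_{**}\to0 .$$
We pass to subsequences freely. Away from the necks, $f$ converges locally in $C^2$. The limits are bounded, so their singularities at the attaching points are removable.

\emph{Step 1: the spheres.} The limit on $S$ lies in the kernel of $\Delta+6$, so it is a spherical harmonic of degree two. It is also odd, because $\rho\sigma=-1$ on $S$. Hence it vanishes, and by symmetry so do the limits on the other spheres.

\emph{Step 2: the constant $c$.} Let $f^0$ and $f^1$ be the limits of $f(s,t)$ and $f(s+\Lambda,t)$. They are bounded functions on $\R\times\R/2P\Z$, even in $t$, and they change sign under $(s,t)\mapsto(-s,P-t)$. Therefore their $h_1$ and $h_3$ coefficients are odd in $s$, and their $h_2$ coefficients are even. On $I$, the functions $b_j=\oint h_jf\,dt$ satisfy
\begin{equation}\label{ode}
b_j''+m_j^2b_j=E_j+c\kappa_j .
\end{equation}
In the resonant cases consider $\mathcal W=b_2'\cos m_2s+m_2b_2\sin m_2s$. For $|s|\le3$ the $h_2$ coefficients of $f^0,f^1$ are even solutions of the homogeneous equation, hence multiples of $\cos m_2s$. Since $\sin m_2\Lambda=0$, it follows that $\mathcal W\to0$ at both ends of $I$. But $\mathcal W'=(E_2+c\kappa_2)\cos m_2s$, and $\int_I\kappa_2\cos m_2s\,ds\gtrsim1$. Thus $c\to0$, and from now on we absorb $c\kappa$ into $E$.

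\emph{Step 3: the limits on the torus.} Now $\cL f^0=\cL f^1=0$. By Lemma \ref{lame}, boundedness and parity,
$$f^j=A_j\sin(m_1s)\,h_1+B_j\cos(m_2s)\,h_2,\qquad j=0,1 .$$
Solve \eqref{ode} starting from each end of $I$, and use $\int_I|E_j|\to0$. We find, uniformly on $I$,
\begin{align*}
b_1\Big/\oint h_1^2\,dt&=A_0\sin m_1s+o(1)=A_1\sin m_1(s-\Lambda)+o(1),\\
b_2\Big/\oint h_2^2\,dt&=B_0\cos m_2s+o(1)=B_1\cos m_2(s-\Lambda)+o(1).
\end{align*}
By \eqref{nonres}, $A_0=A_1=0$. In the nonresonant cases $B_0=B_1=0$ for the same reason. In the resonant cases $f=B_0H_2\circ u+o(1)$ on the support of $\kappa$. Then $\int f\kappa\,dA=0$ gives $B_0=0$, and so $B_1=0$. Thus $f^0=f^1=0$, and $b_1,b_2\to0$ uniformly on $I$.

\emph{Step 4: the long part.} By the definition of $\|\cdot\|_{**}$, we have $b_3'=\Pi+\mathrm{const}$ with $\int_I|\Pi|\to0$. Since $b_3\to0$ at both ends of $I$, it tends to zero uniformly. Let $\mathsf n(s)$ be the $L^2(dt)$ norm of the part of $f$ orthogonal to $h_1,h_2,h_3$. By Lemma \ref{lame}, $\mathsf n''\ge c_0\mathsf n-o(1)$ wherever $\mathsf n>0$, for a fixed $c_0>0$. Since $\mathsf n\to0$ at both ends of $I$, the maximum principle gives $\mathsf n\to0$ uniformly. As $df$ is bounded there, $f\to0$ uniformly on the long part.

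We have shown that $c\to0$, and that $f\to0$ uniformly on $\{r\ge r_1\}$ for every fixed $r_1>0$. Lemma \ref{neck} now gives $\limsup\,\sup|f|\le Cr_1$. For small $r_1$ this is a contradiction.
\end{proof}

\section{Special Legendrian immersions}

We look for $f$ with $\vt_f=0$ and $\|f\|_*\lesssim\tau$. On the long part $Q(f)$ is then of order $\tau^2$. In the mode $h_3$, a general term of this size would produce a response of order $\Lambda^2\tau^2$, which is larger than $\tau$. We use Lemma \ref{flux} to gain a factor of $\Lambda$.

\subsection{The conservation law}
Let $H_3(z)=|z_1|^2-|z_2|^2$, so that $H_3\circ u=h_3$. On the long part write the area form of $X_f$ as $J_f\,ds\,dt$, and put
$$\Phi_f(s)=\oint X_f^*\beta_{H_3},\qquad R(f)=H_3(X_f)\,J_f\,\frac{\sin\vt_f}{\vt_f}-h_3y .$$
Both $R(f)$ and the integrand of $\Phi_f$ are uniformly smooth functions of the $2$-jet of $f$, and $R(0)=0$. By Lemma \ref{flux} and Stokes' theorem,
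$$\Phi_f'=\oint\big(h_3y+R(f)\big)\vt_f\,dt .$$
Here $\vt_f=\frac12\cL f+Q(f)$. Let $\Phi^{(2)}_f$ be $\Phi_f$ minus its constant and linear terms in $f$. Subtracting the constant and linear terms from both sides gives
\begin{equation}\label{cons}
\big(\Phi^{(2)}_f\big)'=Q(f)_3+\oint R(f)\vt_f\,dt .
\end{equation}
Fix a smooth $\chi_2$ which is $0$ on $(-\infty,3]$ and $1$ on $[4,\infty)$. Put $\hat h=h_3/\oint h_3^2y\,dt$ and
$$\tilde Q(f)=Q(f)+\chi_2(|s|_\Lambda)\,\hat h\oint R(f)\vt_f\,dt,$$
where the second term is extended by zero off the long part. If $f$ is equivariant, so is $\tilde Q(f)$. By \eqref{cons}, $\tilde Q(f)_3=(\Phi^{(2)}_f)'$ on $[4,\Lambda-4]$.

\begin{lemma}\label{quad}
Fix $K\geq 1$. If $q$ is large and $\|f\|_*,\|\tilde f\|_*\le K\tau$, then
$$\|\tilde Q(f)-\tilde Q(\tilde f)\|_{**}\le CK\eps\|f-\tilde f\|_*,$$
with $C$ independent of $K$ and $q$.
\end{lemma}

\begin{proof}
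Since $r\ge\sqrt\tau$, we have $r^{-2}\|df\|_{1,w}\le K(\tau^{1/4}+\eps)$, so Lemma \ref{graph} applies. Off the long part the required bound follows from that lemma and
$$r^{-2}(r^{1/2}+\eps)^2\le2r^{-1}+2\eps^2r^{-2}\lesssim(\eps/\tau)\,W .$$
On the long part, both terms of $\tilde Q$ vanish to second order in $f$. Hence
$$\|\tilde Q(f)-\tilde Q(\tilde f)\|_{0,w}\lesssim K\tau\|f-\tilde f\|_*\le K\Lambda\tau\,W\|f-\tilde f\|_* .$$
Let $\Pi$ be the primitive of $(\tilde Q(f)-\tilde Q(\tilde f))_3$ on $I$ which equals $\Phi_f^{(2)}-\Phi_{\tilde f}^{(2)}$ on $[4,\Lambda-4]$. Then $|\Pi|\lesssim K\tau\|f-\tilde f\|_*$, so $\int_I|\Pi|\lesssim K\Lambda\tau\|f-\tilde f\|_*$. Finally, $\Lambda\tau\asymp\eps$ by \eqref{scales}.
\end{proof}

\subsection{Solving the equation}

\begin{prop}\label{exist}
For large $q$ there is a smooth equivariant function $f$ such that $X_f$ is special Legendrian and
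\begin{equation}\label{close}
\|X_f-X\|_{1,w}\lesssim(r^{1/2}+\eps)\,\tau/r .
\end{equation}
\end{prop}

\begin{proof}
Let $\mathcal G:E\mapsto f$ be the operator of Proposition \ref{linear}. Lemma \ref{init}(ii) gives $\|\vt\|_{**}\lesssim\tau$. Choose $K$, independent of $q$, with $\|2\mathcal G\vt\|_*\le K\tau/2$. Since $\eps\to0$, Lemma \ref{quad} shows that
$$f\mapsto-2\,\mathcal G\big(\vt+\tilde Q(f)\big)$$
is a contraction of the ball $\|f\|_*\le K\tau$. Its fixed point satisfies \eqref{close}, by Lemma \ref{graph}. It also satisfies
$$\vt_f+\chi_2(|s|_\Lambda)\,\hat h\oint R(f)\vt_f\,dt=c\kappa$$
for some $c=O(\tau)$.

Thus $\vt_f=0$ off the long part. On the long part $R(f)=O(\tau)$, so on each circle $s=\mathrm{const}$ the operator acting on $\vt_f$ is the identity plus $O(\tau)$. If $\kappa=0$, we conclude that $\vt_f=0$. In the resonant cases we conclude that $\vt_f$ vanishes outside $\{3\le|s|_\Lambda\le4\}$ and equals $c\kappa+O(\tau|c|)$ there. Lemma \ref{flux}, integrated over the closed surface, then gives
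$$0=\int_\Sigma H_2(X_f)\sin\vt_f\,dA_f=c\Big(\int\chi_1\,(H_2\circ u)^2\,dA+O(\tau)\Big).$$
The last integral is bounded away from zero. So $c=0$, and again $\vt_f=0$. This equation is smooth and elliptic at $f$, so $f$ is smooth.
\end{proof}

\section{Embeddedness}

Let $f$ be given by Proposition \ref{exist}. We first need the shape of the sphere parts to order $\tau$. Let $U$ be the function of Lemma \ref{leg} for the limiting value of $p$, extended to be homogeneous of degree two.

\begin{lemma}\label{sphere}
Consider $X_f$ on the sphere part belonging to $S$. Every sequence $q\to\infty$ has a subsequence along which, locally uniformly on $S\setminus\{\pm p\}$, the map $X_f$ tends to the inclusion and
$$\tau^{-1}\Im X_f\to c\,\nabla U$$
for some constant $c\ne0$.
\end{lemma}

\begin{proof}
On compact sets $X_f$ differs from the inclusion by $O(\tau)$ in $C^{1,\alpha}$. So the cone on it is a graph $\Im z=\nabla U_q(\Re z)$, where $U_q$ is homogeneous of degree two and $\Delta U_q=\det\nabla^2U_q$. The functions $U_q/\tau$ are locally bounded in $C^{2,\alpha}$. A subsequence converges to a harmonic function $U_\infty$, so $\cL U_\infty=0$ on $S\setminus\{\pm p\}$. Since $\rho\sigma(z)=-\bar z$, the function $U_\infty$ is odd.

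By \eqref{cat} we have $|\Im X|\asymp|\eta|+|\psi|\asymp\tau/r$ for small fixed $r$. By \eqref{close} it follows that $|\nabla U_\infty|\asymp1/r$ near $\pm p$. So $U_\infty$ has a nonremovable logarithmic singularity at $p$, and $U_\infty-cU$ extends smoothly over $p$ for some $c\ne0$. Being odd, it also extends over $-p$. It is then an odd spherical harmonic of degree two, and so vanishes.
\end{proof}

\begin{prop}\label{emb}
For large $q$, the immersion $X_f$ is an embedding.
\end{prop}

\begin{proof}
Suppose that along a sequence $q\to\infty$ there are points $w\ne w'$ of $\Sigma$ with $X_f(w)=X_f(w')$. After passing to a subsequence, each of the two points is of one of the following types.
\begin{itemize}
\item[(N)] It lies in a neck, and $r\to0$.
\item[(T)] It lies in the torus part, and $r$ is bounded below.
\item[(S)] It lies in a fixed sphere part, and $r$ is bounded below.
\end{itemize}
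Near a point of type (T) or (S), the map $X_f$ differs by $O(\tau)$ in $C^1$ from the parametrization of $T$ or of $\nu^jS$. Recall that $\tau=o(1/q)$.

\emph{Case} (T,S). This contradicts Lemma \ref{pos}(iii), since $\nu T=T$.

\emph{Case} (T,T). By Lemma \ref{pos}(ii), the distance in $T$ between the corresponding points tends to zero. But $X_f$ is injective on a disc of fixed radius about $w$.

\emph{Case} (N,N). The points $\pm\nu^jp$ are distinct, so we may assume that $w$ and $w'$ both lie in $N$. Let $\mathsf d$ be their distance in the metric $d\vs^2+d\phi^2$. From \eqref{cat},
$$|\zeta(X(w))-\zeta(X(w'))|\gtrsim\big(r(w)+r(w')\big)\min(1,\mathsf d).$$
Since $\tau/r\le r$, estimate \eqref{close} shows that $\zeta\circ X_f-\zeta\circ X$ and its derivatives in $(\vs,\phi)$ are $o(r)$ near $w$ and $w'$. So the same inequality holds for $X_f$, a contradiction.

\emph{Cases} (N,T) \emph{and} (N,S). We may assume that $w\in N$. We claim that
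\begin{equation}\label{far}
\dist(X(w),S\cup M)\gtrsim\tau/r(w).
\end{equation}
The distance to $S$ is at least a multiple of $|\eta|=\tau/|\xi|\ge\tau/r$. By Lemma \ref{pos}(i), near $p$ the manifold $M$ is a graph $\xi=\Gamma(\eta,\psi)$ with bounded derivatives. It contains $T$, so $\Gamma(\eta,\ell)=0$. At $X(w)$ we have $|\eta|\le r\to0$, and therefore
$$|\Gamma|\lesssim|\psi-\ell|=2\tau\big|\log|\eta|\big|=o(\tau/|\eta|)=o(|\xi|).$$
So the distance to $M$ is at least a multiple of $|\xi|\ge\tau/r$. This proves \eqref{far}.

By \eqref{close}, $X_f(w)-X(w)=o(\tau/r)$. Hence $\tau^{-1}\dist(X_f(w),S\cup M)\to\infty$. On the other hand, $X_f(w')$ is within $O(\tau)$ of $M$ or of some $\nu^jS$. In the latter case $\nu^jS$ contains the limit of $p$. This forces $\nu^j\in\{I,D\}$, so $\nu^jS=S$. Either way we have a contradiction.

\emph{Case} (S,S). We may assume that $w$ lies in the sphere part belonging to $S$, and that $w'=\nu^jw''$ with $w''$ in that same part. Thus
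\begin{equation}\label{meet}
X_f(w)=\nu^jX_f(w'').
\end{equation}
Let $z$ and $\nu^{-j}z$ be the limits of $X_f(w)$ and $X_f(w'')$. Both lie in $S\setminus\{\pm p\}$, so $\nu^j$ has a real eigenvalue. There are three possibilities.

If $\nu^j=I$, then $w$ and $w'$ converge to the same point, near which $X_f$ is injective.

If $\nu^j=D$, take imaginary parts in \eqref{meet} and divide by $\tau$. Lemma \ref{sphere} gives $\nabla U(z)=D\,\nabla U(Dz)$. By homogeneity, $z$ is then a critical zero of $U-U\circ D$ on $S$. This contradicts Lemma \ref{leg}.

If $\nu^j=\diag(\pm i,\pm i,-1)$, then $z=\pm(0,0,1)$. The imaginary part of the third coordinate of \eqref{meet} gives $\partial_3U(z)=-\partial_3U(-z)$. As $\partial_3U$ is even, $\partial_3U(z)=0$. By homogeneity $U(0,0,1)=0$, which again contradicts Lemma \ref{leg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{precise}]
Take $q$ large and satisfying \eqref{nonres}, and put $\Sigma_q=X_f(\Sigma)$. By Lemma \ref{init} and Propositions \ref{exist} and \ref{emb}, this is an embedded special Legendrian surface of genus $g$. It is $G$-invariant because $f$ is equivariant, which proves (i). Part (ii) follows from the construction, \eqref{scales} and \eqref{close}. By \eqref{close}, the metrics induced by $X_f$ and $X$ are uniformly equivalent. The torus $T$ has area $\pi q\oint y\,dt\asymp q$, and the spheres and necks have bounded area. This proves (iii).
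\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $g=1$ this is the main theorem of \cite{Has}. For $g\ge2$ take the cones on the surfaces $\Sigma_q$. Isometric cones have links of equal area, and the areas of the $\Sigma_q$ tend to infinity. Hence infinitely many of these cones are pairwise non-isometric.
\end{proof}

\end{document}
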